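# Regularity of branching junctions of immiscible fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the surface tensions are unequal, four or more immiscible fluids can meet along an edge, and this edge can split into two. We prove, in every dimension, that near such a splitting the interfaces and the two edges are $C^{1,\alpha}$ for all $\alpha<1/2$. We also show that splitting does occur, and that our estimate fails for $\alpha>1/2$. For four fluids, under one genericity condition on the tensions, this describes every minimizer outside a closed set of codimension three.

## 1. Introduction

A configuration of $N$ immiscible fluids in an open set $D\subset\mathbb R^d$, $d\ge3$, is a partition $E=(E_1,\dots,E_N)$ of $D$ into sets of locally finite perimeter, the *phases*. Its energy in $A\subset D$ is
$$P(E;A)=\sum_{i<j}\sigma_{ij}\,\mathcal H^{d-1}(\Sigma_{ij}\cap A),\qquad \Sigma_{ij}=\partial^*E_i\cap\partial^*E_j .$$
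The surface tensions $\sigma_{ij}=\sigma_{ji}>0$ are fixed and satisfy
$$\sigma_{ij}<\sigma_{ik}+\sigma_{kj}\qquad\text{for distinct }i,j,k.\tag{1.1}$$
We write $\Sigma=\bigcup\Sigma_{ij}$, and $\nu_{ij}$ for the unit normal to $\Sigma_{ij}$ pointing into $E_i$. The set where two partitions differ is denoted by $E\Delta F$.

We call $E$ a *$\Lambda$-minimizer* in $D$ if
$$P(E;B)\le P(F;B)+\Lambda|E\Delta F|$$
whenever $B\Subset D$ is a ball and $E\Delta F\Subset B$. Minimizers with prescribed volumes, with or without gravity, have this property locally (see [16, Theorem 29.14]).

Our subject is the structure of $E$ near an edge where several fluids meet. We write $z=(x,y)\in\mathbb R^2\times\mathbb R^{d-2}$ and identify $\mathbb R^2$ with $\mathbb R^2\times\{0\}$.

**Definition 1.1.** A *junction* of order $m\ge3$ is, up to relabeling the phases, a family $p^0=(p^0_1,\dots,p^0_N)$ of points of $\mathbb R^2$ such that:

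- $p^0_1,\dots,p^0_m$ are the consecutive vertices of a strictly convex polygon, and $|p^0_i-p^0_{i+1}|=\sigma_{i,i+1}$, with indices modulo $m$;
- $|p^0_i-p^0_j|<\sigma_{ij}$ for all other pairs, except that equality may hold for one diagonal $\{1,l\}$, $3\le l\le m-1$. That diagonal is then called *critical*.

The *cone* $\mathbf C$ of the junction has the $m$ phases $\mathbf C_i=\{z:\ p^0_i\cdot x>p^0_j\cdot x\text{ for all }j\le m,\ j\ne i\}$.

The cone is minimizing. If there is a critical diagonal, its edge can be split into two parallel edges, joined by a strip of $\Sigma_{1l}$, at no cost in energy. For $p\in(\mathbb R^d)^N$ we define the *excess measure*
$$\mu_p=\mu_p^E=\sum_{i<j}\big(\sigma_{ij}-(p_i-p_j)\cdot\nu_{ij}\big)\,\mathcal H^{d-1}\llcorner\Sigma_{ij}.$$

**Theorem 1.2 (Regularity near a junction).** *Let $p^0$ be a junction and $\alpha\in(0,1/2)$. There are $\varepsilon_0,r_0,C>0$ with the following property. Let $E$ be a $\Lambda$-minimizer in $B_2$ with $|(E\Delta\mathbf C)\cap B_2|+\Lambda\le\varepsilon_0$. Then there are two $C^{1,\alpha}$ graphs $\Gamma^\pm=\{x=\gamma^\pm(y)\}$ such that, in $B_{r_0}$:*

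1. *Only the phases $1,\dots,m$ are present. Each $\overline{\Sigma_{i,i+1}}$ is a $C^{1,\alpha}$ hypersurface with boundary. Its boundary is $\Gamma^+$ if $i<l$, and $\Gamma^-$ if $i\ge l$.*
2. *The edges $\Gamma^+$ and $\Gamma^-$ are tangent wherever they meet. If there is no critical diagonal, they coincide and bound all $m$ hypersurfaces.*
3. *The only other interface is $\Sigma_{1l}$. It is a graph joining $\Gamma^-$ to $\Gamma^+$ over the set $\{\gamma^+\ne\gamma^-\}$.*
4. *On each of these interfaces,*
$$\big\|\sigma_{ij}\nu_{ij}-(p^0_i-p^0_j)\big\|_{C^{0,\alpha}}\le C\big(\mu_{p^0}(B_1)+\Lambda\big)^{1/2}.\tag{1.2}$$

A point of $\Gamma^+\cap\Gamma^-$ which is a limit of points of $\Gamma^+\setminus\Gamma^-$ is called a *branching point*.

**Theorem 1.3 (Branching occurs).** *For every junction with a critical diagonal there are $0$-minimizers $E^k$ in $B_2$, converging to $\mathbf C$, each of which has a branching point. Along this sequence (1.2) fails for every $\alpha>1/2$, whatever $C$ and $r_0$.*

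For four fluids we call the tensions *non-planar* if there are no points $p_1,\dots,p_4\in\mathbb R^2$ with $|p_i-p_j|=\sigma_{ij}$ for all $i,j$. This holds whenever their Cayley–Menger determinant is nonzero.

**Corollary 1.4 (Four fluids).** *Let $N\le3$, or let $N=4$ and the tensions be non-planar. Let $E$ be a $\Lambda$-minimizer in $D$. Then $\overline\Sigma\cap D$ is the disjoint union of two sets $\mathrm{Reg}$ and $\mathrm{Sing}$ such that:*

1. *Near each point of $\mathrm{Reg}$, either $\overline\Sigma$ is a $C^{1,\alpha}$ hypersurface between two phases, or $E$ is as in Theorem 1.2 with $m\in\{3,4\}$, up to a similarity. This holds for every $\alpha<1/2$.*
2. *$\mathrm{Sing}$ is closed in $D$ and has Hausdorff dimension at most $d-3$. It is locally finite if $d=3$.*

Critical diagonals occur for an open set of tensions. For example, let $\sigma_{12}=\sigma_{23}=\sigma_{34}=\sigma_{41}=1$ and $\sigma_{13}=\sigma_{24}=3/2$. The unit rhombus with diagonals $3/2$ and $\sqrt7/2$ is a junction with a critical diagonal, and it persists when the tensions are perturbed.

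### 1.1. Regularity of minimizing partitions

For equal tensions, Taylor [19] proved Plateau's laws in $\mathbb R^3$. Simon [18] and Colombo, Edelen and Spolaor [6] extended them to the top strata in higher dimension. In that case every edge is a triple junction.

For unequal tensions, existence and almost everywhere regularity go back to Almgren [1], White [21] and Leonardi [15]. Planar minimizers were studied by Morgan [17], and minimizing cones by Lawlor and Morgan [14] and by Futer et al. [12]. Blow-ups for three fluids are analyzed in [4]. Results on the regularity of the singular set were announced by White [20]. We claim no novelty for triple junctions, which are within reach of Simon's method.

That method, also used for edges of higher order in [7], needs a *no-hole* condition: near each point of the edge of the cone, the minimizer must have a point of at least the same density. The condition is false when there is a critical diagonal, since by (1.1) both edges of a split junction have smaller density than $\mathbf C$. To our knowledge, Theorem 1.2 is the first regularity result at a junction which can split, even for $d=3$.

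We do not reach the endpoint $\alpha=1/2$. Nor do we treat cones with several critical pairs, or with a critical pair involving an absent phase. This is why Corollary 1.4 stops at four fluids.

### 1.2. Closed, open and branching points on the edge

The angles at an edge of order $m\ge4$ are not determined by the tensions, because a polygon with given sides can flex. They obey an inequality: the sheets $\Sigma_{12},\dots,\Sigma_{l-1,l}$ together pull on the edge with a force of size $|p_1-p_l|$, which cannot exceed $\sigma_{1l}$. Where the edge is closed ($\Gamma^+=\Gamma^-$) the inequality may be strict. Where it is open, equality holds. At a branching point the strip $\Sigma_{1l}$ ends in a cusp.

The same picture appears in the two-phase Bernoulli problem, whose branching points were analyzed by De Philippis, Spolaor and Velichkov [9]. We take our main idea from their paper. One enlarges the class of model solutions to include the split ones, and one keeps the ordering of the two free boundaries when linearizing. The limit is then a thin obstacle problem. Related linearizations appear in [5, 8].

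### 1.3. Excess decay at a junction

Theorem 1.2 follows from a decay estimate for $\mu_p$ which holds at every point and every small scale. The measure $\mu_p$ is the defect in the paired calibration inequality of [14]. Such defects are used as relative energies in [11].

*Compactness.* In [9] compactness comes from a partial Harnack inequality. That argument uses the comparison principle, which is not available for partitions. Instead, we choose a split cone at each point of small excess, in a Lipschitz way, using the selection theorem of Fefferman and Shvartsman [10]. This gives a Lipschitz approximation whose sheets meet exactly as those of the models do.

*The linearized problem.* The heights of the $m$ sheets converge to harmonic functions on a half-space. These decouple into Dirichlet problems, two Neumann problems and one Signorini problem, whose unknown is the width of the strip. The Signorini inequality says exactly that the improved polygon still satisfies $|p_1-p_l|\le\sigma_{1l}$.

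**Structure of the paper.** Section 2 collects preliminary facts and describes the model solutions. Section 3 proves the decay of the excess, and Section 4 the main results. The appendices contain the Lipschitz approximation and the infiltration argument.

## 2. Basic properties of minimizers

### 2.1. Compactness and flat points

By (1.1), $P$ is lower semicontinuous for $L^1_{\rm loc}$ convergence [2]. The following facts are then standard, and are proved as for equal tensions; see [15, 16, 21], and [22] for the last one.

**Proposition 2.1.**

1. *If $E$ is a $\Lambda$-minimizer in $D$, $B_r(z)\Subset D$ and $\Lambda r\le1$, then $\mathcal H^{d-1}(\Sigma\cap B_r(z))\le Cr^{d-1}$.*
2. *A sequence of $\Lambda_k$-minimizers with $\Lambda_k\to0$ has a subsequence converging in $L^1_{\rm loc}$ to a $0$-minimizer. The energies converge weakly as measures.*
3. *Every blow-up of a $\Lambda$-minimizer is a conical $0$-minimizer. If it is a cylinder, its cross-section is minimizing.*
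4. *The points at which no blow-up is invariant along a $(d-2)$-plane form a set of Hausdorff dimension at most $d-3$.*

The next lemma combines the infiltration lemma of White and Leonardi with De Giorgi's theorem. We recall the proof in Appendix B.

**Lemma 2.2 (Flat points).** *For $\beta\in(0,1/2)$ there are $\varepsilon_*,r_*,C>0$ with the following property. Let $H$ consist of one phase, or of two phases $i,j$ separated by a hyperplane through $0$. Let $E$ be a $\Lambda$-minimizer in $B_2$ with $|(E\Delta H)\cap B_2|+\Lambda\le\varepsilon_*$. Then only the phases of $H$ are present in $B_{r_*}$. In the second case $\Sigma_{ij}\cap B_{r_*}$ is a $C^{1,\beta}$ graph, and for every unit vector $n$*
$$\|\nu_{ij}-n\|^2_{C^{0,\beta}(\Sigma_{ij}\cap B_{r_*})}\le C\Big(\int_{\Sigma_{ij}\cap B_1}|\nu_{ij}-n|^2+\Lambda\Big).$$

### 2.2. Calibrations and excess

We fix a junction $p^0$. A pair of phases is *tight* if it is a side of the polygon or the critical diagonal. For $p\in(\mathbb R^d)^N$ and $1\le i\le m$ set
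$$\sigma_i=\sigma_{i,i+1},\qquad a_i=p_i-p_{i+1},\qquad a_0=p_1-p_l,\qquad \kappa(p)=\sigma_{1l}-|a_0| .$$
With $I^+=\{1,\dots,l-1\}$ and $I^-=\{l,\dots,m\}$ we have
$$a_0=\sum_{i\in I^+}a_i=-\sum_{i\in I^-}a_i.\tag{2.1}$$
Let $\mathcal P$ be the set of all $p$ with $|p-p^0|\le\delta_0$, $|a_i|=\sigma_i$ for $1\le i\le m$, and $\kappa(p)\ge0$. Here $\delta_0>0$ is small, and the points $p_i$ need not be coplanar. If there is no critical diagonal, we set $\kappa=0$ and omit everything with index $0$.

For $p\in\mathcal P$ let $n_i=a_i/|a_i|$, and let $\tau_i\in\mathbb R^2$ be a unit vector orthogonal to $a_i$, depending continuously on $p$. At $p^0$ we take $\tau_1,\dots,\tau_m$ to be the outer normals of the polygon, and $\tau_0$ to point towards the side of the diagonal containing $p^0_2$. Thus, at $p^0$, one and the same rotation by a right angle takes each $n_i$ to $\tau_i$, $0\le i\le m$.

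On a tight interface the density of $\mu_p$ is
$$\sigma_{ij}-|p_i-p_j|+\tfrac12|p_i-p_j|\,\Big|\nu_{ij}-\frac{p_i-p_j}{|p_i-p_j|}\Big|^2 .\tag{2.2}$$
On the other interfaces it lies between two positive constants. Hence, for $p,p'\in\mathcal P$,
$$\begin{aligned}\mu_p&\ge\kappa(p)\,\mathcal H^{d-1}\llcorner\Sigma_{1l}\ge0,\\ \mu_{p'}&\le C\mu_p+C|p-p'|^2\,\mathcal H^{d-1}\llcorner\Sigma+\kappa(p')\,\mathcal H^{d-1}\llcorner\Sigma_{1l}.\end{aligned}\tag{2.3}$$

We also have $\mu_p=P(E;\cdot)-\operatorname{div}\sum_ip_i\mathbf 1_{E_i}$. Therefore $\mu_p$ is lower semicontinuous on open sets, and every partition satisfies $P(E;B_r)\le\mu_p(B_r)+Cr^{d-1}$. If $E$ is a $\Lambda$-minimizer and $F$ is any partition, replacing $E$ by $F$ in $B_r$ gives, for almost every $r$,
$$\mu^E_p(B_r)\le\mu^F_p(B_r)+C\,\mathcal H^{d-1}\big((E\Delta F)\cap\partial B_r\big)+\Lambda|(E\Delta F)\cap B_r|.\tag{2.4}$$

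**Lemma 2.3.** *The map sending $p$ to the lengths $|p_i-p_j|$ of the tight pairs is a submersion at $p^0$. So is the map sending $(p_2,\dots,p_{l-1})$ to $(|a_i|)_{i\in I^+}$, with $p_1,p_l$ fixed, and likewise for $I^-$.*

*Proof.* Consider a linear relation among the differentials of the lengths. At a vertex which is not an endpoint of the critical diagonal, it gives a relation between two non-parallel sides, whose coefficients must vanish. Every side contains such a vertex. The coefficient of the diagonal then vanishes too. ∎

So, near $p^0$, any small change of these lengths can be achieved by a change of $p$ of comparable size.

### 2.3. Model solutions and blow-up limits

For $\xi\in\mathbb R^2$ and $s\ge0$ put $\xi^-=\xi$, $\xi^+=\xi+s\tau_0$ and
$$f_j(z;\xi,s)=\begin{cases}(p^0_j-p^0_1)\cdot(x-\xi^+),&1\le j\le l,\\ (p^0_j-p^0_1)\cdot(x-\xi^-),&l\le j\le m.\end{cases}$$
The *model* $M(\xi,s)$ is the partition whose $j$-th phase is the set where $f_j$ is the largest of these functions. Its interfaces are the products with $\mathbb R^{d-2}$ of the rays $\xi^\pm+\mathbb R_+\tau_i$, $i\in I^\pm$, and of the segment $[\xi^-,\xi^+]$. Without a critical diagonal we allow only $s=0$.

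A *face* is the set $\{1,\dots,m\}$ or, if there is a critical diagonal, one of the *smaller faces* $\{1,\dots,l\}$ and $\{l,\dots,m,1\}$. The cone $\mathbf C^J$ of a face $J$ is defined like $\mathbf C$, using only the indices in $J$.

**Lemma 2.4 (Zero excess).** *Let $B$ be a ball or $\mathbb R^d$. Suppose that $\mu^E_{p^0}(B)=0$, and that the set $J$ of phases present in $B$ has at least two elements.*

1. *We have $J\subset\{1,\dots,m\}$, and there are constants $c_j$ such that $E_j$ is the set where $p^0_j\cdot z+c_j$ is largest among $j\in J$.*
2. *Near each point, $E$ consists of one phase, or of a tight pair separated by a hyperplane, or it is a translate of the cone of a face.*
3. *If $B=\mathbb R^d$, then on every bounded set $E$ coincides with a model.*

*Proof.* Only tight interfaces are present, so $J\subset\{1,\dots,m\}$. On them $p^0_i-p^0_j=\sigma_{ij}\nu_{ij}$. The derivative of $v=\sum p_i^0\mathbf 1_{E_i}$ is therefore $\sum\sigma_{ij}\nu_{ij}\otimes\nu_{ij}\,\mathcal H^{d-1}\llcorner\Sigma_{ij}$, which is symmetric and nonnegative. So $v$ is the gradient of a convex function. This function is the maximum of its tangent affine functions, which proves (1).

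Near a point, only the affine functions which are maximal there matter. If there are at least three, cyclically consecutive ones share an interface and so form a tight pair. Their indices thus form a face, which proves (2).

If $B=\mathbb R^d$ and $|J|\ge3$, the cross-section of $\overline\Sigma$ is a tree. It has one ray for each side of the polygon $J$, and its bounded edges correspond to diagonals. So $J$ is a face, and the only possible bounded edge corresponds to the critical diagonal. Hence $E$ is a model or a translate of the cone of a smaller face. On a bounded set the latter, like a tight pair of half-spaces, agrees with a model having $|\xi|$ or $s$ large. ∎

The next lemma is needed only for Corollary 1.4. It is essentially known [12, 14], and we include a proof.

**Lemma 2.5 (Planar cones).** *Under the assumptions of Corollary 1.4, a minimizing cone in $\mathbb R^2$ with at least three rays is the cross-section of the cone of a junction.*

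*Proof.* Let $A_1,\dots,A_m$ be the sectors in cyclic order. Let the ray between $A_k$ and $A_{k+1}$ have direction $\tau_k$, tension $\sigma_k$, and normal $n_k$ pointing into $A_k$. Stationarity gives $\sum\sigma_k\tau_k=0$. Hence all sectors have angle less than $\pi$, and there are points with $p_k-p_{k+1}=\sigma_kn_k$. They are the vertices of a strictly convex polygon whose normal cones are the $A_k$.

Two non-adjacent sectors $A_j,A_k$ divide the rays into two groups, and one group spans an angle less than $\pi$. Let $V\neq0$ be the sum of the vectors $\sigma_i\tau_i$ over that group, so that $|V|=|p_j-p_k|$. Move the common endpoint of the group to $tV/|V|$, and separate $A_j$ from $A_k$ by the segment from $0$ to that point. The energy changes by $t(\sigma-|V|)+o(t)$. Here $\sigma$ is the tension between the fluids in $A_j$ and $A_k$, or zero if they are the same fluid. So they are different fluids, and $|p_j-p_k|\le\sigma$.

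Thus $m\le N$. If $m=4$, non-planarity allows at most one critical diagonal. It remains to find $p_4$ when $m=3$ and $N=4$.

Let $p_4$ minimize $\max_{i\le3}|p_4-p_i|/\sigma_{i4}$, and suppose that the minimum $T$ is at least $1$. Then $p_4$ lies in the convex hull of those $p_i$ which attain the maximum. If it lay on the segment between two of them, we would have $\sigma_{ij}=T(\sigma_{i4}+\sigma_{j4})$, against (1.1). So $p_4$ is interior to the triangle, and $|p_4-p_i|=T\sigma_{i4}$ for $i=1,2,3$. By non-planarity, $T>1$.

Now fill the bounded triangle $\{p_4\cdot x+1>\max_{i\le 3} p_i\cdot x\}$ with the fourth fluid. For the tensions $T\sigma_{i4}$ the new partition has zero excess, hence the same energy as the cone. For the true tensions it has less, a contradiction. So $T<1$. ∎

## 3. Excess decay

For a $\Lambda$-minimizer set $\mathbf e(p,z,r)=r^{1-d}\mu_p(B_r(z))+\Lambda r$.

**Theorem 3.1 (Excess decay).** *For every $\alpha\in(0,1/2)$ there are $\varepsilon_1,\rho_1,C_1>0$ with the following property. Let $E$ be a $\Lambda$-minimizer in $B_1$, and let $p\in\mathcal P$ satisfy $|p-p^0|+\mathbf e(p,0,1)\le\varepsilon_1$. Then there are $\rho\in[\rho_1,1/2]$ and $p'\in\mathcal P$ such that*
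$$|p'-p|^2\le C_1\,\mathbf e(p,0,1),\qquad \mathbf e(p',0,\rho)\le\rho^{2\alpha}\,\mathbf e(p,0,1).$$

The proof is by contradiction. In Section 3.4 it is reduced to the study of $\Lambda_k$-minimizers $E^k$ in $B_1$, points $p^k\in\mathcal P$ and numbers $\varepsilon_k>0$ as follows. With $\mu_k=\mu^{E^k}_{p^k}$ and $\kappa_k=\kappa(p^k)$,
$$\begin{gathered}\varepsilon_k,\Lambda_k\to0,\qquad p^k\to p^0,\qquad \mu_k(B_1)\le C\varepsilon_k^2,\qquad E^k\to\mathbf C^J\text{ for a face }J,\\ \text{and either }\kappa_k=0\text{ for all }k,\text{ or }\kappa_k/\varepsilon_k\to\infty.\end{gathered}\tag{3.1}$$
We pass to subsequences freely, and often drop the index $k$.

**Convention.** We write Sections 3.1–3.3 for the main case, in which $J=\{1,\dots,m\}$ and there is a critical diagonal. In the other cases the sheets are indexed by the sides of $J$, there is one edge $\gamma^+=\gamma^-$, and the strip and the variable $s$ are omitted. If $J$ is a smaller face, the diagonal is one of its sides. The area of $\Sigma_{1l}$ is then bounded below, so (2.3) and (3.1) force $\kappa_k=0$, and this side behaves like the others.

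### 3.1. Lipschitz approximation

**Definition 3.2.** Let $p\in\mathcal P$. An *$\eta$-network* consists of maps $\gamma^\pm:\mathbb R^{d-2}\to\mathbb R^2$, maps $Z_i:[0,\infty)\times\mathbb R^{d-2}\to\mathbb R^2$ for $1\le i\le m$, and a function $W_0$, such that:

- $Z_i(r,y)-r\tau_i$ is $\eta$-Lipschitz, and $Z_i(0,y)=\gamma^\pm(y)$ for $i\in I^\pm$;
- the functions $u^\pm=\gamma^\pm\cdot\tau_0$ satisfy $s:=u^+-u^-\ge0$;
- $W_0$ is $\eta$-Lipschitz on $\{(u,y):u^-(y)\le u\le u^+(y)\}$, and $W_0(u^\pm(y),y)=-a_0\cdot(\gamma^\pm(y),y)$.

Its *sheets* are the sets $S_i=\{(Z_i(r,y),y)\}$, and their *heights* are $W_i(r,y)=-a_i\cdot(Z_i(r,y),y)$. Its *strip* is
$$S_0=\{z:\ u^-(y)\le x\cdot\tau_0\le u^+(y),\ \ -a_0\cdot z=W_0(x\cdot\tau_0,y)\}.$$

For fixed $y$, the slice of $S_i$ is a curve whose tangent is within $C\eta$ of $\tau_i$. If $\eta$ is small, these curves form an embedded tree with the same cyclic order as a model. Indeed, curves leaving the same vertex have distinct directions. Moreover, for $i\in I^+$ and $j\in I^-$, the vectors $-\tau_j,\tau_0,\tau_i$ have positive scalar product with the vector from the midpoint of side $j$ to that of side $i$. So the path formed by these three curves is a graph.

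A network therefore defines a partition $F$ with $\Sigma_{i,i+1}=S_i$ and $\Sigma_{1l}=S_0$, up to null sets. The tangential gradient of $a_i\cdot z$ on $S_i$ has length $|a_i|\sin\vartheta$, where $\vartheta$ is the small angle between the normal and $n_i$. By (2.2), up to constant factors,
$$\mu^F_p\llcorner S_i\simeq|\nabla W_i|^2\,dr\,dy\quad(i\ge1),\qquad \mu_p^F\llcorner S_0\simeq\big(|\nabla W_0|^2+\kappa(p)\big)\,du\,dy.\tag{3.2}$$

**Lemma 3.3 (Lipschitz approximation).** *For every small $\eta>0$ there are $\delta>0$ and $r_1\in(0,1/4)$ with the following property. Let $E$ be a partition of $B_1$, and $J$ a face with $|E_i|\le\delta$ for $i\notin J$. Let $p\in\mathcal P$ satisfy $|p-p^0|\le\delta$, and set*
$$G=\{z\in B_{r_1}:\ \mu_{p^0}(B_r(z))\le\delta r^{d-1}\text{ for all }r\le1/2\}.$$
*Then $E$ coincides almost everywhere on $G$ with an $\eta$-network with phases $J$ and $|\gamma^\pm(0)|\le C$.*

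The proof is in Appendix A. We now fix $\eta$ so small that the remarks above apply to all the $C\eta$-networks constructed below, and we set $R_0=r_1/2$.

### 3.2. Compactness of the linearizing sequence

Write $B_R^+=\{(r,y):r>0,\ r^2+|y|^2<R^2\}$ and $B_R'=\{|y|<R\}$. For $w:B_R^+\to\mathbb R^m$ set
$$\mathcal D(w;R)=\sum_{i=1}^m\frac1{2\sigma_i}\int_{B_R^+}|\nabla w_i|^2 .$$
Define a linear map $L_p:\mathbb R^2\times\mathbb R\to\mathbb R^m$ by
$$L_p(\xi,s)_i=-a_i\cdot(\xi+s\tau_0)\quad(i\in I^+),\qquad L_p(\xi,s)_i=-a_i\cdot\xi\quad(i\in I^-).$$
We write $L_k=L_{p^k}$ and $L=L_{p^0}$. These maps are injective, because each of $I^\pm$ contains two non-parallel sides.

Assume (3.1), and let $F^k$ be the network given by Lemma 3.3 for $E^k$ and $p^k$. We reparametrize its sheets so that $(Z_i-\gamma^\pm)\cdot\tau_i=r$. Let $\overline W\in\mathbb R^m$ be the mean of $W=(W_1,\dots,W_m)$ over $B^+_{R_0}$. The linearizing sequence is
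$$w^k=(W-\overline W)/\varepsilon_k .$$

**Lemma 3.4 (Compactness).** *Along a subsequence, the following hold.*

1. *In $B_{2R_0}$ we have $|E^k\Delta F^k|=o(\varepsilon^2)$, and the corresponding interfaces of $E^k$ and $F^k$ differ by sets of area at most $C\varepsilon^2$. Moreover $Z_i-r\tau_i\to0$ uniformly on $B^+_{R_0}$.*
2. *$w^k\rightharpoonup w$ in $H^1(B_{R_0}^+)$, and $\sum_iw_i(0,y)$ is constant.*
3. *There are affine functions $\bar\xi_k,\bar s_k\to0$ and $O_k\to O$ of $y$ such that*
$$\overline W+\big(a_i\cdot(0,y)\big)_i=L_k(\bar\xi_k,\bar s_k)+\varepsilon O_k.\tag{3.3}$$
*The pair $\varepsilon^{-1}(\gamma^--\bar\xi_k,\ s-\bar s_k)$ converges in $L^2(B'_{R_0})$ to a pair $(X,S)$, and*
$$w(0,y)+O(y)=L\big(X(y),S(y)\big).\tag{3.4}$$
4. *One of three cases occurs:*
   - *closed: $\kappa_k/\varepsilon\to\infty$, $\bar s_k=0$ and $S=0$;*
   - *obstacle: $\kappa_k=0$, $\bar s_k=0$ and $S\ge0$;*
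   - *free: $\kappa_k=0$ and $\bar s_k/\varepsilon\to+\infty$ uniformly on $B'_{R_0/4}$.*

When there is no strip, we set $S=0$ and count the case as closed.

*Proof.* **Step 1: the bad set.** We have $\mu_{p^0}\le\mu_k+C|p^k-p^0|\mathcal H^{d-1}\llcorner\Sigma$. So, for large $k$, each point of $B_{r_1}\setminus G$ is the center of a ball with $\mu_k(B_r)>\delta r^{d-1}/2$. By Vitali's lemma, $B_{r_1}\setminus G$ is covered by a set $U=\bigcup B_{\rho_j}(z_j)$ with $\sum\rho_j^{d-1}\le C\varepsilon^2$. Hence $|U|\le C\varepsilon^{2d/(d-1)}=o(\varepsilon^2)$.

In $U'=\bigcup B_{2\rho_j}(z_j)$ the interfaces of both partitions have area at most $C\varepsilon^2$. If $z\notin U'$ and $B_{\rho_j}(z_j)$ meets $B_\rho(z)$, then $\rho_j<\rho$. Therefore
$$|U\cap B_\rho(z)|\le C\rho\,\mathfrak m(B_{2\rho}(z)),\qquad\text{where }\mathfrak m=\sum\rho_j^{d-1}\delta_{z_j}.$$
The finite measure $\mathfrak m$ is concentrated on $U'$, so its $(d-1)$-density vanishes $\mathcal H^{d-1}$-almost everywhere outside $U'$. At such points $U$ has Lebesgue density zero, and $E^k$ and $F^k$ have the same blow-ups. This proves the area bound in (1). It also gives
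$$\mu^{F^k}_{p^k}(B_{2R_0})\le C\varepsilon^2.\tag{3.5}$$

The networks are equi-Lipschitz, so they converge locally uniformly to a network. This limit equals $\mathbf C^J$ in $B_{2R_0}$. By our choice of parameter, its sheets there are $Z_i=r\tau_i$. This completes (1). In particular $\gamma^\pm$ and $s$ tend to zero uniformly on $B'_{R_0}$.

**Step 2: the traces.** By (3.2) and (3.5), $w^k$ is bounded in $H^1$. So it converges weakly in $H^1$, strongly in $L^2$, and its traces converge strongly in $L^2$. Also
$$|a_0\cdot(\gamma^+-\gamma^-)|^2=|W_0(u^+,y)-W_0(u^-,y)|^2\le s\int_{u^-}^{u^+}|\partial_uW_0|^2\,du .$$
Hence $\gamma^+-\gamma^-=s\tau_0+o(\varepsilon)$ in $L^2(B'_{R_0})$. By (2.1), $\sum_iW_i(0,y)=-a_0\cdot(\gamma^+-\gamma^-)=o(\varepsilon)$, which gives (2). Moreover
$$\varepsilon w^k(0,y)+\overline W+\big(a_i\cdot(0,y)\big)_i=L_k(\gamma^-,s)+o(\varepsilon)\qquad\text{in }L^2(B'_{R_0}).$$
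Define $\bar\xi_k,\bar s_k,O_k$ by (3.3), with $O_k$ orthogonal to the range of $L_k$. The last identity shows that $O_k$ is bounded, and (3) follows.

**Step 3: the width of the strip.** Since $s\ge0$, the negative part of $\bar s_k$ is $O(\varepsilon)$ in $L^2(B'_{R_0})$. Looking at the cap where $y\cdot\nabla\bar s_k\le-R_0|\nabla\bar s_k|/2$, we find
$$R_0|\nabla\bar s_k|/2\le\bar s_k(0)+C\varepsilon .$$
By (3.2) and (3.5) we also have $\kappa_k\int_{B'_{R_0}}s\le C\varepsilon^2$.

If $\bar s_k(0)/\varepsilon\to+\infty$, then $\bar s_k\ge\bar s_k(0)/2-C\varepsilon$ on $B'_{R_0/4}$. Thus $\kappa_k=o(\varepsilon)$, so $\kappa_k=0$ by (3.1), and we are in the free case.

Otherwise $\bar s_k/\varepsilon$ is bounded. We absorb $L_k(0,\bar s_k)$ into $\varepsilon O_k$ and take $\bar s_k=0$. Then $s/\varepsilon\to S$, so $S\ge0$. If $\kappa_k/\varepsilon\to\infty$, then $\int s=o(\varepsilon)$ and $S=0$. ∎

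We next identify $w$ in terms of $E^k$ itself. By Lemma 2.2, on compact subsets of $B_{R_0}\setminus\{x=0\}$ the interfaces of $E^k$ are graphs converging in $C^1$ to those of the cone. Let $\widehat W_i$ be the function $-a_i\cdot z$ on the $i$-th graph, in the coordinates $(r,y)=(x\cdot\tau_i,y)$. By (2.2), on this graph
$$\mu_k=(1+o(1))\,\frac{|\nabla\widehat W_i|^2}{2\sigma_i}\,dr\,dy .\tag{3.6}$$
By Lemma 3.4(1), $\widehat W_i(r,y)-W_i(r-\gamma^\pm\cdot\tau_i,y)=o(\varepsilon^2)$ in $L^1_{\rm loc}$. The shift tends to zero, so $(\widehat W_i-\overline W_i)/\varepsilon\rightharpoonup w_i$ in $H^1_{\rm loc}(B^+_{R_0})$. Hence, for $t\ge0$ and $R\le R_0$,
$$\liminf_k\varepsilon^{-2}\mu_k(B_R\cap\{|x|>t\})\ge\sum_i\frac1{2\sigma_i}\int_{B_R^+\cap\{r>t\}}|\nabla w_i|^2.\tag{3.7}$$

### 3.3. The linearized problem

A map $w'\in H^1(B^+_{R_0};\mathbb R^m)$ is *admissible* if $w'(0,\cdot)+O=L(X',S')$ for some pair $(X',S')$, where $S'=0$ in the closed case and $S'\ge0$ in the obstacle case.

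Give $\mathbb R^m$ the scalar product $\langle v,v'\rangle=\sum v_iv_i'/\sigma_i$. Let $\zeta$ be the component of $L(0,1)$ orthogonal to $T=L(\mathbb R^2\times\{0\})$. Then
$$\mathbb R^m=(\operatorname{range}L)^\perp\oplus T\oplus\mathbb R\zeta .\tag{3.8}$$
For an admissible map, the trace of $w'+O$ has first component zero, second component arbitrary, and third component $S'\zeta$. Working with each component separately, we see that Lipschitz admissible maps are dense in $H^1$ among admissible maps.

**Lemma 3.5 (The linearized problem).** *Assume (3.1). Let $R_1\le R_0/4$, and suppose that $E^k$ is a $C\varepsilon_k^2$-minimizer in $B_{R_1}$. Then, for all but countably many $R<R_1$,*
$$\lim_k\varepsilon^{-2}\mu_k(B_R)=\mathcal D(w;R)\le\mathcal D(w';R)$$
*for every admissible $w'$ which equals $w$ outside $B^+_{R'}$ for some $R'<R$.*

*Proof.* **Step 1: the choice of radius.** Extend $W_0$ beyond the strip by
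$$W_0(u,y)=\sum_{i\in I^+}W_i(u-u^+,y)\ \ (u>u^+),\qquad W_0(u,y)=-\sum_{i\in I^-}W_i(u^--u,y)\ \ (u<u^-).$$
By (2.1) the extension is continuous, hence $C\eta$-Lipschitz. Put $\overline W_0=\sum_{I^+}\overline W_i$ and $Q=\{|u|<R_0/2,\ |y|<R_0/2\}$. The function $(W_0-\overline W_0)/\varepsilon$ has gradient bounded in $L^2(Q)$, by (3.5), and is bounded in $L^2(Q\cap\{u>u^+\})$. So it is bounded in $H^1(Q)$.

Let $\beta_k$ be the measure on $\mathbb R$ defined by
$$\varepsilon^2\beta_k(A)=\sum_{i\ge1}\int_{B^+_{R_0}\cap\{|(r,y)|\in A\}}|\nabla W_i|^2+\int_{Q\cap\{|y|\in A\}}|\nabla W_0|^2+\kappa_k\int_{B'_{R_0}\cap\{|y|\in A\}}s .$$
These measures are bounded, so $\beta_k\rightharpoonup\beta$. Fix $R<R_1$ with $\beta(\{R\})=0$, and a small $t>0$ with $R+3t<R_1$.

**Step 2: a network with prescribed heights.** Let $w'$ be any Lipschitz admissible map, with associated pair $(X',S')$. Let $\hat a_i$ be the projection of $a_i$ on $\mathbb R^2$. Set
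$$\begin{gathered}\gamma'^-=\bar\xi_k+\varepsilon X',\qquad s'=\bar s_k+\varepsilon S',\qquad\gamma'^+=\gamma'^-+s'\tau_0,\qquad W_0'=-a_0\cdot(\gamma'^+(y),y),\\ Z_i'(r,y)=\gamma'^\pm(y)+r\tau_i-\varepsilon\big(w_i'(r,y)-w_i'(0,y)\big)\,\hat a_i/|\hat a_i|^2 .\end{gathered}\tag{3.9}$$
In all three cases, $s'\ge0$ and $\kappa_ks'=0$ on $B'_{R_0/4}$ for large $k$. By (3.3), the heights satisfy $(W'-\overline W)/\varepsilon\to w'$ in the Lipschitz norm. In the same norm $Z_i'-r\tau_i\to0$. Since $W_0'=\sum_{I^+}W_i'(0,\cdot)$, the function $(W_0'-\overline W_0)/\varepsilon$ is bounded in that norm.

**Step 3: gluing.** Let $\lambda(r,y)\in[0,1]$ equal $1$ on $B^+_{R-t}$ and $0$ outside $B^+_R$, with $|\nabla\lambda|\le2/t$. Set
$$\tilde Z_i=(1-\lambda)Z_i+\lambda Z_i' .$$
The heights $\tilde W_i$ are interpolated in the same way. So are $\tilde\gamma^\pm$, $\tilde u^\pm$ and $\tilde s$, with $\lambda=\lambda(0,y)$. In particular $\tilde s\ge0$ and $\kappa_k\tilde s\le\kappa_ks$.

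The strip needs more care, because its width changes. With $\lambda=\lambda(0,y)$, put
$$A^\pm(u,y)=(1-\lambda)\,W_0(u-\tilde u^\pm+u^\pm,y)+\lambda W_0'(y).$$
For $\tilde u^-\le u\le\tilde u^+$ define
$$\tilde W_0=(1-\theta)A^-+\theta A^+,\qquad\theta=(u-\tilde u^-)/\tilde s .$$
This has the required values at $u=\tilde u^\pm$. The arguments of $W_0$ in $A^+$ and $A^-$ differ by $\lambda(s-s')$, and
$$\lambda(1-\lambda)|s-s'|\le(1-\lambda)s+\lambda s'=\tilde s .$$
So $A^+=A^-$ where $\tilde s=0$. Elsewhere $|\nabla\theta|\le C/\tilde s$, and $|A^+-A^-|/\tilde s$ is at most the mean of $|\partial_uW_0|$ between the two arguments.

All these arguments lie in an interval $|u|\le h_k$ with $h_k\to0$. By Jensen's inequality, for almost every $y\in B'_{R_1}$,
$$\int_{\tilde u^-}^{\tilde u^+}|\nabla\tilde W_0|^2\,du\le C\int_{|u|\le h_k}\Big(|\nabla W_0|^2+|\nabla W_0'|^2+t^{-2}|W_0-W_0'|^2\Big)du .$$
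The last two terms have integral $o(\varepsilon^2)$ in $y$. Indeed $h_k\to0$, and the squares of a bounded sequence in $H^1(Q)$ are equi-integrable.

The primed and unprimed data are uniformly $o(1)$ apart where they are interpolated. So for large $k$ we have defined a $C\eta$-network $\tilde F^k$, and it equals $F^k$ outside $B_{R+t}$.

Over $B^+_{R-t}$ its sheets have excess $\varepsilon^2(\mathcal D(w';R-t)+o(1))$, as in (3.6). Over $B'_{R-t}$ its strip has excess at most $C\varepsilon^2\int s'=o(\varepsilon^2)$. On the rest we use (3.2). With $\Omega_t=B^+_{R+3t}\setminus B^+_{R-t}$ we obtain
$$\begin{aligned}\limsup_k\varepsilon^{-2}\mu_{p^k}^{\tilde F^k}(B_{R+2t})\le{}&\mathcal D(w';R)+C\beta([R-t,R+3t])\\&+C\int_{\Omega_t}\big(|\nabla w'|^2+t^{-2}|w-w'|^2\big).\end{aligned}\tag{3.10}$$

**Step 4: comparison.** By Lemma 3.4(1) and Fubini's theorem, there is a radius in $(R+t,R+2t)$ at which (2.4) holds for $E^k$ and $\tilde F^k$ with boundary term $o(\varepsilon^2)$. The volume term is also $o(\varepsilon^2)$, since both partitions converge to $\mathbf C^J$. So $\limsup\varepsilon^{-2}\mu_k(B_R)$ is at most the right side of (3.10).

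By density this bound holds for all admissible $w'\in H^1$. Take $w'$ as in the statement and let $t\to0$. We get $\limsup\varepsilon^{-2}\mu_k(B_R)\le\mathcal D(w';R)$. We conclude by (3.7) and by the choice $w'=w$. ∎

From now on $R_1=R_0/4$, unless stated otherwise. Combining the lemma with (3.6) and (3.7), we see that $\nabla\widehat W_i/\varepsilon\to\nabla w_i$ strongly in $L^2_{\rm loc}(B^+_{R_1})$. We also see that the excess does not concentrate on the edge:
$$\lim_{t\to0}\limsup_k\varepsilon^{-2}\mu_k(B_R\cap\{|x|\le t\})=0\qquad\text{for }R<R_1.\tag{3.11}$$

**Lemma 3.6 (Regularity for the linearized problem).** *Near the origin, $w$ is $C^{1,1/2}$ up to $\{r=0\}$. On $\{r=0\}$ we have $\sum_i\partial_rw_i\,n_i=0$. The function*
$$g=\sum_{i\in I^+}\partial_rw_i\;n_i\cdot\tau_0=-\langle\partial_rw,L(0,1)\rangle$$
*satisfies there $g\ge0$ and $gS=0$ in the obstacle case, and $g=0$ in the free case.*

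*Proof.* Since $O$ is affine and independent of $r$, the map $w+O$ is also a local minimizer of $\mathcal D$. The problem decouples along (3.8). The first component is harmonic with zero trace, and the second is harmonic with zero normal derivative. Both are smooth by reflection. The third is of one of these two kinds in the closed and free cases.

In the obstacle case, the third component locally minimizes the Dirichlet integral among functions with nonnegative trace. Such minimizers are $C^{1,1/2}$ up to the flat boundary, by the theorem of Athanasopoulos and Caffarelli [3].

Variations of $X$ give $\sum_i\partial_rw_i\,n_i=0$, and variations of $S$ give the conditions on $g$. ∎

### 3.4. Proof of Theorem 3.1

Suppose that the statement fails for $\varepsilon_1=\rho_1=1/k$ and $C_1=k$. Let $E^k,p^k$ be counterexamples, and put $\varepsilon_k^2=\mathbf e(p^k,0,1)>0$. Fix $\alpha'\in(\alpha,1/2)$. It suffices to find, along a subsequence, points $p'^k\in\mathcal P$ such that
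$$|p'^k-p^k|\le C\varepsilon_k,\qquad\limsup_k\varepsilon_k^{-2}\mu_{p'^k}(B_\rho)\le C\rho^{d-1+2\alpha'}\quad\text{for all small }\rho.\tag{3.12}$$
Here $C$ may depend on the sequence. Indeed $\Lambda_k\rho\le\rho\varepsilon_k^2$, so fixing $\rho$ small and then taking $k$ large gives a contradiction.

If $\kappa_k/\varepsilon_k$ is bounded, we use Lemma 2.3 to move $p^k$ by $O(\varepsilon_k)$ so that $\kappa_k=0$. By (2.3) we still have $\mu_k(B_1)\le C\varepsilon_k^2$. The partitions converge to a limit with zero excess. After a fixed dilation, this limit has one of the three forms in Lemma 2.4(2) in all of $B_1$.

*Case 1: one phase.* By Lemma 2.2 there is no interface near the origin, and we take $p'^k=p^k$.

*Case 2: a tight pair $i,j$.* We have $|p_i^k-p_j^k|=\sigma_{ij}$; for the diagonal this follows as in the Convention. Choose $z_k\in\Sigma_{ij}$ with $z_k\to0$, and apply Lemma 2.2 with exponent $\alpha'$. A rotation of size $O(\varepsilon_k)$ takes $p^k_i-p^k_j$ to $\sigma_{ij}\nu_{ij}(z_k)$. Applying it to all of $p^k$, we get (3.12).

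*Case 3: the cone of a face $J$.* Now (3.1) holds and Lemmas 3.4–3.6 apply. Regard
$$\nabla w_i(0)=\big(\partial_rw_i(0)\,\tau_i,\ \nabla_yw_i(0)\big)$$
as a vector of $\mathbb R^d$; it is orthogonal to $n_i$. These vectors add up to zero, by Lemma 3.6 and Lemma 3.4(2). So there are $q_j\in\mathbb R^d$, $j\in J$, with
$$q_i-q_{i+1}=\nabla w_i(0)$$
along the sides of $J$.

The displacement $q$ preserves the lengths of these sides to first order. If $J$ is a smaller face, we use Lemma 2.3 to extend $q$ so that the same holds for the remaining sides. We set $q_j=0$ for $j>m$. In the main case, the first-order change in the length of the diagonal is
$$n_0\cdot(q_1-q_l)=\sum_{i\in I^+}\partial_rw_i(0)\,\tau_i\cdot n_0=-g(0),$$
because $\tau_i\cdot n_0=-n_i\cdot\tau_0$.

By Lemma 2.3 there is $p'=p^k+\varepsilon q+o(\varepsilon)$ with the correct side lengths, and with $\kappa(p')=\kappa_k+\varepsilon g(0)$ in the main case and $\kappa(p')=0$ otherwise. For large $k$ we have $\kappa(p')\ge0$. This follows from $\kappa_k/\varepsilon\to\infty$ in the closed case, and from Lemma 3.6 in the other two. Thus $p'\in\mathcal P$.

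We claim that, for small $\rho$,
$$\kappa(p')\,\mathcal H^{d-1}(\Sigma_{1l}\cap A)\le2\mu_k(A)+o(\varepsilon^2)\qquad\text{for Borel sets }A\subset B_\rho .$$
If $\kappa(p')\le2\kappa_k$, this follows from (2.3). The only other possibility is the obstacle case with $g(0)>0$. Then $S=0$ on $B'_\rho$, and Lemma 3.4 gives
$$\mathcal H^{d-1}(\Sigma_{1l}\cap B_\rho)\le C\int_{B_\rho'}s+C\varepsilon^2=o(\varepsilon).$$
Since $\kappa(p')=O(\varepsilon)$, the claim follows.

The area of $\Sigma\cap B_\rho\cap\{|x|\le t\}$ is at most $Ct$, by Proposition 2.1(1). Hence, by (2.3) and the claim, (3.11) holds also for $\mu_{p'}$ in $B_\rho$. Away from the edge, the heights relative to $p'$ are $\widehat W_i-\varepsilon\nabla w_i(0)\cdot z+o(\varepsilon)$ in $C^1$. The strong convergence and Lemma 3.6 now give
$$\limsup_k\varepsilon^{-2}\mu_{p'}(B_\rho)\le\sum_i\frac1{2\sigma_i}\int_{B^+_\rho}|\nabla w_i-\nabla w_i(0)|^2\le C\rho^{d}.$$
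This proves (3.12). ∎

## 4. Proof of the main results

### 4.1. Proof of Theorem 1.2 and Corollary 1.4

*Proof of Theorem 1.2.* By Proposition 2.1(2), $e_0=\mu_{p^0}(B_1)+\Lambda$ is as small as we wish if $\varepsilon_0$ is small. Fix $z\in B_{1/2}$ and iterate Theorem 3.1, starting from $p^0$ in $B_{1/2}(z)$. We obtain radii $t_h\to0$, with ratios in $[\rho_1,1/2]$, and points $p^{(h)}\in\mathcal P$ such that
$$\mathbf e(p^{(h)},z,t_h)+|p^{(h+1)}-p^{(h)}|^2\le Ce_0t_h^{2\alpha}.$$
The iteration never stops, because $|p^{(h)}-p^0|\le C\sqrt{e_0}$.

Let $p(z)=\lim p^{(h)}$, and let $n_{ij}(z)$ be the direction of $p_i(z)-p_j(z)$. By (2.2) and Proposition 2.1(1), for all $r\le1/2$ and all tight pairs,
$$\int_{\Sigma_{ij}\cap B_r(z)}|\nu_{ij}-n_{ij}(z)|^2\le Ce_0r^{d-1+2\alpha},\qquad\mu_{p^0}(B_r(z))\le C\sqrt{e_0}\,r^{d-1}.\tag{4.1}$$

The second bound gives $G=B_{r_1}$ in Lemma 3.3, so $E$ is an $\eta$-network in $B_{r_1}$. This proves (3), and it proves (1) with Lipschitz regularity. The first bound gives $\nu_{ij}(z)=n_{ij}(z)$ at almost every $z\in\Sigma_{ij}$.

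Let $z,z'\in B_{r_1/10}$ and $r=|z-z'|$. If a tight interface has area at least $cr^{d-1}$ in $B_{2r}(z)$, then (4.1) at $z$ and at $z'$ gives
$$|n_{ij}(z)-n_{ij}(z')|\le C\sqrt{e_0}\,r^\alpha.\tag{4.2}$$
This applies to a sheet containing $z$. It applies to the strip if $z$ lies on it at distance at least $r$ from $\Gamma^+\cup\Gamma^-$.

If instead $z$ is within $r$ of $\Gamma^\pm$, then (4.2) applies to all the sheets with $i\in I^\pm$. Their vectors $a_i$ have fixed length, so (2.1) gives (4.2) for the diagonal as well. Together with $|p(z)-p^0|\le C\sqrt{e_0}$, this proves (4).

Each sheet is now a graph with $C^{0,\alpha}$ gradient over a Lipschitz domain. By Whitney's theorem it extends to a $C^{1,\alpha}$ hypersurface. The extensions of two consecutive sheets in $I^\pm$ are transversal. Near the origin they meet in a $C^{1,\alpha}$ graph over $\{x=0\}$, which must be $\Gamma^\pm$. This proves (1).

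Finally, $\gamma^+-\gamma^-$ takes values in a narrow convex cone around $\tau_0$. So its differential vanishes at each of its zeros, which proves (2). ∎

*Proof of Corollary 1.4.* Let $\mathrm{Reg}$ be the set of points of $\overline\Sigma\cap D$ at which some blow-up is invariant along a $(d-2)$-plane. Such a blow-up is not a single phase, by Lemma 2.2. By Lemma 2.5 it is a pair of half-spaces or the cone of a junction. Lemma 2.2 and Theorem 1.2 then give (1).

They also show that all nearby points of $\overline\Sigma$ belong to $\mathrm{Reg}$; on $\Gamma^+\cap\Gamma^-$ we use the tangency of the edges. So $\mathrm{Sing}$ is closed. Its dimension is bounded by Proposition 2.1(4).

Let $d=3$, and suppose that singular points $z_k\ne z$ converge to $z\in D$. Rescale around $z$ by $|z_k-z|$. A subsequence converges to a minimizing cone, and the rescaled points converge to some $z_*\neq0$. Every blow-up of the cone at $z_*$ is invariant along a line. So, for large $k$, Lemma 2.2 or Theorem 1.2 applies to the rescaled partitions in a fixed small ball around $z_*$. This contradicts $z_k\in\mathrm{Sing}$. ∎

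### 4.2. Proof of Theorem 1.3

Let $\psi(r,y)=\operatorname{Re}(y_1+\mathrm ir)^{3/2}$, which solves the Signorini problem, and let $w^*=\psi\zeta$. Then $w^*$ is a minimizer in the obstacle case with $O=0$. It has
$$S=(y_1)_+^{3/2},\qquad g=\tfrac32\langle\zeta,\zeta\rangle\,(y_1)_-^{1/2}.$$
Cut $w^*$ off outside $B_2^+$. Let $\varepsilon=\varepsilon_k\to0$, and let $F_*^k$ be the network (3.9) with $w'=w^*$, $p=p^0$, $\bar\xi_k=0$ and $\bar s_k=0$.

Fix $R_1=R_0/4$. Among the partitions equal to $F_*^k$ outside $B_1$, let $E^k$ minimize
$$P(E;\overline{B_1})+\sqrt\varepsilon\,|(E\Delta F_*^k)\setminus B_{R_1}| .$$
It is a $\sqrt\varepsilon$-minimizer in $B_1$ and a $0$-minimizer in $B_{R_1}$. Comparison with $F_*^k$ gives
$$\mu_{p^0}^{E^k}(B_1)\le C\varepsilon^2,\qquad|(E^k\Delta F^k_*)\setminus B_{R_1}|\le C\varepsilon^{3/2}.\tag{4.3}$$
Any limit has zero excess and equals $\mathbf C$ outside $B_{R_1}$. By Lemma 2.4(1) it is $\mathbf C$. So (3.1) holds with $p^k=p^0$.

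By (4.3), outside $B_{R_1}$ and away from the edge the heights of $E^k$ are $\varepsilon w^*+o(\varepsilon)$ in $L^1$. Hence $\overline W=O(\varepsilon)$, and we may replace $\overline W$ by $0$ in Lemma 3.4. We are then in the obstacle case with $O=0$, and $w=w^*$ outside $B^+_{R_1}$.

By Lemma 3.5, $w$ is a local minimizer in $B^+_{R_1}$, as is $w^*$. A cutoff and Hardy's inequality allow us to compare each of them with their average. Strict convexity gives $w=w^*$.

Apply Theorem 1.2 to $E^k$ in $B_{R_1}$, where $\Lambda=0$. In a fixed ball $B_\rho$, the functions $(\sigma_i\nu_{i,i+1}-a_i)/\varepsilon$ are bounded in $C^{0,1/4}$. So they converge to $\nabla w_i^*$ uniformly up to the edge. For $\alpha>1/2$, the map $\nabla w^*$ is not $C^{0,\alpha}$ in any neighborhood of the origin. In view of (4.3), the estimate (1.2) fails for such $\alpha$.

Since $s/\varepsilon\to(y_1)_+^{3/2}$, the open set $\{s>0\}$ meets $B'_{\rho/2}$ for large $k$. Suppose that it contains $B'_{\rho/2}$ for infinitely many $k$. Stationarity of the blow-ups along $\Gamma^+$ then gives
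$$\Big|\sum_{i\in I^+}\sigma_i\nu_{i,i+1}\Big|=\sigma_{1l}=|a_0|\qquad\text{on }\Gamma^+\text{ over }B'_{\rho/2}.$$
In the limit, $-g=n_0\cdot\sum_{I^+}\nabla w_i^*=0$ on $B'_{\rho/2}$. This is false where $y_1<0$.

So, for large $k$, the set $\{s>0\}$ has a boundary point in $B'_{\rho/2}$, and the point of $\Gamma^+$ over it is a branching point. Dilating $B_{R_1}$ to $B_2$ finishes the proof. ∎

## Appendix A. Proof of Lemma 3.3

We use two known results.

**Finiteness principle** (Fefferman and Shvartsman [10, Theorem 1.1]). *Let $\mathcal M$ be a metric space, and let $K(z)\subset\mathbb R^q$ be nonempty, compact and convex for each $z\in\mathcal M$. Suppose that $K$ has a $\lambda$-Lipschitz selection on every subset of $\mathcal M$ with at most $2^q$ points. Then it has a $C(q)\lambda$-Lipschitz selection on $\mathcal M$.*

**Error bound** (Hoffman [13]). *For every matrix $A$ there is a constant $C$ such that, whenever $\Pi=\{c:Ac\le b\}$ is nonempty, $\operatorname{dist}(c,\Pi)\le C|(Ac-b)_+|$ for all $c$.*

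Let $G'$ be the set of points $z\in G$ at which some phase $i(z)$ has density one. It has full measure in $G$.

**Step 1: lower density.** Let $\theta=\frac12\min_{i\le m}|\mathbf C_i\cap B_1|$. We claim that, if $\delta$ is small,
$$|E_{i(z)}\cap B_r(z)|\ge\theta r^d\qquad\text{for }z\in G',\ r\le1/4.\tag{A.1}$$
If not, take counterexamples with $\delta\to0$, and rescale by the smallest radius at which equality holds. They converge to a partition $M$ of $B_2$ with zero excess. For some $i$ it satisfies $|M_i\cap B_\rho|\ge\theta\rho^d$ for all $\rho\le1$, with equality at $\rho=1$.

So $M$ is not a single phase, and $0\in\overline{M_i}$. By Lemma 2.4(1), $M_i\supset\mathbf C_i\cap B_2$. This gives $|M_i\cap B_1|\ge2\theta$, a contradiction.

Taking $r=1/4$ in (A.1), we see that $i(z)\in J$ for small $\delta$.

**Step 2: one model for a finite set.** Let $\eta'\in(0,1)$ be small. For a finite set $Y\subset G'$ define the polyhedron
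$$\Pi(Y)=\big\{(\xi,s):\ s\ge0,\ \ f_j(z;\xi,s)-f_{i(z)}(z;\xi,s)\le C_0\eta'\operatorname{diam}Y\ \text{ for }z\in Y,\ j\in J\big\},$$
where $C_0=\max\sigma_{ij}$. If $J$ is a smaller face, or there is no critical diagonal, we also require $s=0$. For a smaller face this loses nothing, since the inequalities involve only one of $\xi^\pm$.

We claim that $\Pi(Y)\ne\emptyset$ if $r_1$ and $\delta$ are small in terms of $\eta'$. For $Y=\{(x,y)\}$ take $(\xi,s)=(x,0)$. Otherwise let $r=\operatorname{diam}Y$ and $z_0\in Y$.

By compactness and Lemma 2.4(3), there is $K=K(\eta')\ge2$ with the following property. If $\mu_{p^0}(B_{Kr}(z_0))\le r^{d-1}/K$, then
$$|(E\Delta M)\cap B_{2r}(z_0)|<\theta(\eta'r)^d$$
for some $M$ which is a model or a single phase. The hypothesis holds if $r_1\le1/(4K)$ and $\delta\le K^{-d}$.

By (A.1), $M_{i(z)}$ meets $B_{\eta'r}(z)$ for every $z\in Y$. In particular, if $M$ is a single phase, that phase is in $J$, and $M$ agrees with a model on the ball. The parameters of the model satisfy the required inequalities, and the claim follows.

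**Step 3: selection on at most eight points.** Let $|Y|\le8$. A subset $Y'\subset Y$ with at least two points splits into two nonempty parts at distance at least $\operatorname{diam}Y'/8$. To see this, project on a diameter and cut at the largest gap. Repeating the splitting gives a tree of subsets of $Y$ whose leaves are points.

The inequalities defining the sets $\Pi(Y')$ have coefficient vectors in a fixed finite set. So Hoffman's bound holds with a uniform constant. Applying it at the origin, we find $c_Y\in\Pi(Y)$ with $|c_Y|\le C$.

If $Y''$ is one of the two parts of $Y'$, then $c_{Y'}$ violates the inequalities of $\Pi(Y'')$ by at most $C_0\eta'\operatorname{diam}Y'$. So we can choose $c_{Y''}\in\Pi(Y'')$ with
$$|c_{Y''}-c_{Y'}|\le C\eta'\operatorname{diam}Y'.$$
For distinct $z,z'\in Y$, let $Y'$ be the smallest set of the tree containing both. Then
$$|c_{\{z\}}-c_{\{z'\}}|\le C\eta'\operatorname{diam}Y'\le C\eta'|z-z'| .$$
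All the chosen points lie in a fixed closed ball $\overline B\subset\mathbb R^3$.

**Step 4: the network.** Apply the finiteness principle to $z\mapsto\Pi(\{z\})\cap\overline B$ on $G'$. Extend the selection to $\mathbb R^d$ componentwise, and take the positive part of the last component. We obtain a $C\eta'$-Lipschitz map $z\mapsto(\xi(z),s(z))$ with $s\ge0$. Set
$$F_j=\{z:\ f_j(z;\xi(z),s(z))>f_i(z;\xi(z),s(z))\text{ for all }i\in J\setminus\{j\}\}.$$
At each $z\in G'$ the function $f_{i(z)}$ is maximal. So $E=F$ almost everywhere on $G$, provided that ties for the maximum occur only on a null set.

The maps $\Phi^\pm(z)=(x-\xi^\pm(z),y)$ are $C\eta'$-Lipschitz perturbations of the identity. By the description of the models, ties occur exactly on the following sets, where the $\tau_i$ are taken at $p^0$:

- the sheets $(Z_i(r,y),y)=(\Phi^\pm)^{-1}(r\tau_i,y)$, with $r\ge0$ and $i\in I^\pm$;
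- the part of the Lipschitz graph $(\Phi^-)^{-1}(\mathbb R\tau_0\times\mathbb R^{d-2})$ where $\Phi^+\cdot\tau_0\le0\le\Phi^-\cdot\tau_0$.

Along each slice of that graph, the functions $\Phi^\pm\cdot\tau_0$ are strictly increasing. They vanish at $(\gamma^\pm(y),y)=(\Phi^\pm)^{-1}(0,y)$. So the second set is a strip running from $\gamma^-$ to $\gamma^+$.

Thus $F$ is a $C(\eta'+\delta)$-network relative to $p$. We conclude by taking $\eta'$ and $\delta$ small. ∎

## Appendix B. Proof of Lemma 2.2

Suppose that the phases of $H$ are among $\{1,2\}$. Put $U=\bigcup_{k\ge3}E_k$ and $V(r)=|U\cap B_r|$. Let $\tilde\sigma_{12}=\sigma_{12}$, and $\tilde\sigma_{jk}=\sigma_{jk}-c$ for all other pairs. By (1.1), $\tilde\sigma$ is a metric if $c>0$ is small. The function $\phi(k)=\min\{\tilde\sigma_{1k},\sigma_{12}\}$ is $1$-Lipschitz for this metric, with $\phi(1)=0$ and $\phi(2)=\sigma_{12}$.

For $t\in(0,\sigma_{12})$, relabel the phases inside $B_r$: those with $\phi\le t$ become phase $1$, and the others become phase $2$. The mean over $t$ of the new energy in $B_r$ is
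$$\sum_{j<k}|\phi(j)-\phi(k)|\,\mathcal H^{d-1}(\Sigma_{jk}\cap B_r)\le P(E;B_r)-c\operatorname{Per}(U;B_r).$$
Only $U$ has been relabeled. So minimality gives $c\operatorname{Per}(U;B_r)\le CV'(r)+\Lambda V(r)$ for almost every $r<2$.

Since $V\le\varepsilon_*$, the isoperimetric inequality yields $V^{(d-1)/d}\le CV'$. If $V(3/2)>0$, integration gives $V(2)\ge c'>0$, which is impossible for small $\varepsilon_*$.

So only two phases are present in $B_{3/2}$, and $E_1$ is a $(\Lambda/\sigma_{12})$-minimizer of perimeter there. The remaining assertions are the density estimates and the $C^{1,\beta}$ regularity theorem for such sets [16, Theorems 21.11 and 26.3]. ∎
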